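# Robustly learning mixtures of Gaussians under unknown truncation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of learning a mixture of $k$ arbitrary Gaussians in $\mathbb R^d$ from samples that are truncated to unknown sets and then corrupted, in an $\eta$-fraction of positions, by an adversary. Each component may have its own survival set, given by any Boolean combination of constantly many polynomial inequalities of constant degree. For constant $k$, and with weights and survival probabilities bounded below by a constant, we give a polynomial-time algorithm that recovers every component to total variation error $\eta^{\Omega(1)}$. The error does not depend on $d$, and no separation is assumed. Earlier polynomial-time algorithms for unknown truncation handle only one Gaussian.

For one Gaussian we obtain the nearly optimal error $O(\eta^{1-\zeta})$ for every fixed $\zeta>0$. This answers a question of Liu, Sridharan, Steurer and Wiedmer, who obtained $O(\sqrt d\,\eta^{1/2-\zeta})$ for halfspaces. When the components share a halfspace, or any polynomial threshold function, we also recover the mixing weights and the set.

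The key ingredient is a dimension-free isolation lemma. If a differential operator nearly annihilates a truncated mixture when tested on polynomials of bounded degree, then it nearly annihilates every untruncated component.

## 1 Introduction

We study estimation from truncated samples, where a data point is recorded only if it lies in a survival set. The problem goes back to Galton, Pearson and Fisher. Its algorithmic study in high dimension began with [DGTZ18], who learn a Gaussian in polynomial time given oracle access to the set. They also show that the task is impossible when the set is unknown and arbitrary.

For unknown sets of bounded Gaussian surface area, [KTZ19, LMZ24] reach accuracy $\varepsilon$ in time $d^{\mathrm{poly}(1/\varepsilon)}$. This cannot be improved to a polynomial in the statistical query model [DKPZ24]. Polynomial time was first achieved for halfspaces and boxes [LMZ24]. Liu, Sridharan, Steurer and Wiedmer [LSSW26] then obtained optimal sample complexity for halfspaces. Most recently, Vári-Kakas and Wiedmer [VW26] obtained polynomial time for every set of constant *boundary vanishing degree*. This quantity, written $\mathrm{BVD}(S)$, is the least degree of a nonzero polynomial that vanishes on $\partial S$. A Boolean combination of polynomial inequalities has BVD at most the sum of their degrees.

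In all these results the population is a single Gaussian. Without truncation that assumption has been removed, first by allowing mixtures [MV10, BS10] and then by also allowing adversarial outliers [DKK+19, LM21, BDJ+22]. Under unknown truncation, we know of no polynomial-time algorithm even for two Gaussians cut by one halfspace. Outliers were introduced to this setting by [LSSW26]. Their error bound is informative only when $\eta<1/d$, and they ask whether it can be improved. This leads to the following question:

> *Can mixtures of Gaussians be learned efficiently and robustly when the truncation is unknown?*

### 1.1 Main contributions

We give a positive answer for all sets of constant BVD. Write $G|_S$ for the Gaussian $G$ conditioned on $S$.

**Theorem 1.1** (Informal, see Theorem 5.1). *Fix $k$, $m$ and $\alpha>0$. Let $P=\sum_{i\le k}\pi_i\,G_i|_{S_i}$, where the $G_i$ are arbitrary Gaussians, $\pi_i\ge\alpha$, $G_i(S_i)\ge\alpha$ and $\mathrm{BVD}(S_i)\le m$. Given an $\eta$-corrupted sample from $P$, one can recover every $G_i$ to total variation error $O(\eta^{c})$ in time $\mathrm{poly}(d/\eta)$. Here $c>0$ depends only on $k$ and $m$.*

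For uncorrupted data, taking $\eta=\Theta(\varepsilon^{1/c})$ gives accuracy $\varepsilon$ in time $\mathrm{poly}(d/\varepsilon)$. The exponent $c$ must decrease with $k$ even without truncation [HK18]. The exponent of $d$ must grow with $m$ [VW26], and for statistical query algorithms also with $k$ [DKS17].

**A single Gaussian.** For $k=1$ we come arbitrarily close to the linear error rate, which is a lower bound already without truncation.

**Theorem 1.2** (Informal, see Theorem 6.1). *Fix $m$ and $\zeta>0$. Given an $\eta$-corrupted sample from $G|_S$, where $\mathrm{BVD}(S)\le m$ and $G(S)\ge\alpha$, one can learn $G$ to total variation error $\mathrm{poly}(1/\alpha)\cdot\eta^{1-\zeta}$ in time $(d/\alpha\eta)^{O(m/\zeta)}$.*

Compared with [LSSW26, Theorem 1.2], this removes the factor $\sqrt d$ and improves the exponent from $1/2-\zeta$ to $1-\zeta$. It also drops the requirements that $S$ be a halfspace, that its mass be at most $0.99$, and that the covariance be bounded below.

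**Extension to the weights and the set.**

**Theorem 1.3** (Informal, see Theorem 7.1). *Suppose that a mixture $Q$ of $k$ Gaussians is truncated to an unknown set $S=\{g>0\}$ with $\deg g\le m$. Under the same lower bounds on weights and masses, one can learn both the untruncated mixture $Q$ and the set $S$ to error $O(\eta^c)$ in time $\mathrm{poly}(d/\eta)$.*

This covers halfspaces, slabs and ellipsoids. The case $S=\mathbb R^d$ is the robust learnability of Gaussian mixtures [LM21, BDJ+22], for weights bounded below.

| Paper | Components | Unknown set | Error under corruption |
|---|---|---|---|
| [LMZ24] | 1 | halfspace or box | not treated |
| [LSSW26] | 1 | halfspace | $\sqrt d\,\eta^{1/2-\zeta}$ |
| [VW26] | 1 | constant BVD | not treated |
| [LM21, BDJ+22] | $k$ | no truncation | $\eta^{\Omega(1)}$ |
| Theorem 1.1 | $k$ | constant BVD | $\eta^{\Omega(1)}$ |
| Theorem 1.2 | 1 | constant BVD | $\eta^{1-\zeta}$ |

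*Table 1: Polynomial-time algorithms.*

Our results have three limits. For general sets of constant BVD we recover the components, but not the weights or the sets. In Theorems 1.1 and 1.3 the exponent of the running time depends on $\alpha$. Finally, our exponents are large, and we do not match the running time of [LSSW26].

**High-level overview and comparison to prior work.** Truncation breaks the usual tools for mixtures. The moments are no longer polynomials in the parameters, and a projection of a truncated Gaussian is not a truncated Gaussian. We work with the differential equations that the density satisfies.

From [VW26] we take the idea of integrating by parts against a multiple of the boundary polynomial and treating that polynomial as an unknown. Their first-order equation holds for one Gaussian, but not for a mixture. Our new steps are the isolation lemma, a spectral construction of a constant-dimensional space that contains the parameters, and a test for candidate parameters. All three are dimension-free, which is what makes the algorithm robust.

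### 1.2 Related work

**Truncated learning.** Mixtures have been studied under *known* truncation, for two symmetric components [NP20] and in one dimension [TA23]. Integration by parts is used for a known set in [FGS25]. It is used for recovery from exact moments in [Bat09, LP15, BJL19].

**Gaussian mixtures.** Liu and Moitra [LM21] eliminate components by applying differential operators to a generating function, and our elimination step is inspired by theirs. We also use three familiar ideas: choosing a scale at which the components have a gap [MV10], separating distant components by quadratics [BDH+20], and searching a low-dimensional subspace [BDJ+22].

**Robust estimation.** For mixtures, our rough initial estimates come from the list-decoding algorithm of Ivkov and Kothari [IK22], which we use as a black box. For one Gaussian we adapt the covariance filter of [DKK+19]. Our robust estimation of polynomial moments, and its use for learning threshold functions, follow [DKS18].

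## 2 Technical overview

Suppose first that all components are comparable to the standard Gaussian $\gamma$. Write $dG_i/d\gamma=e^{r_i}$, so that $s_i=\nabla r_i$ is an affine map. It suffices to find the $s_i$. Let $g$ be a polynomial that vanishes on all the boundaries.

**Isolating a component.** A differential operator with polynomial coefficients sends $e^{r_i}$ to $F_ie^{r_i}$ for some polynomial $F_i$. If the test functions are divisible by a power of $g$, integration by parts has no boundary terms. The low-degree moments can therefore certify that $\sum_i\pi_iF_i\,G_i|_{S_i}$ is small.

We show that each $F_i$ is then small. If all components are close together, the $F_i$ are nearly equal and cannot cancel. Otherwise we remove a distant component $j$ with a power of $\nabla-s_j$, and use induction.

**A subspace of constant dimension.** The first two derivatives of $e^{r_i}$ at a point $x$ form a vector that determines the parameters of $G_i$. These $k$ vectors span a space whose orthogonal projection is a rational function $K(x)/h(x)$ of bounded degree. Thus $hI-K$ gives an annihilating operator, and $K$ has bounded Frobenius norm.

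An eigenvalue computation finds some pair $(h,K)$ with these two properties. By isolation, the $k$ vectors are approximate eigenvectors of $K(x)$ with eigenvalue $h(x)$. The Frobenius bound leaves only constantly many large eigenvalues, so we can enumerate candidates in their span.

**Testing.** A tuple of candidates defines an explicit annihilator. We ask whether some polynomial multiple of it is consistent with the moments. By isolation, this happens only if every true component is near a candidate.

**Arbitrary mixtures.** We split the components into clusters that are polynomially well conditioned and polynomially far apart. Misclassified points are treated as further corruptions.

**Organization.** Section 3 contains preliminaries, and Section 4 proves the isolation lemma. Sections 5, 6 and 7 prove Theorems 1.1, 1.2 and 1.3, respectively.

## 3 Preliminaries

### 3.1 Notation

An *instance* is a distribution $P=\sum_i\pi_iP_i$ on $\mathbb R^d$, $d\ge2$, with at most $k$ components $P_i=G_i|_{S_i}$. The $G_i$ are nondegenerate Gaussians, and
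$$\pi_i\ge\alpha,\qquad G_i(S_i)\ge\alpha,\qquad \mathrm{BVD}(S_i)\le m .$$
Taking a product, we fix a nonzero polynomial $g$ of degree at most $km$ that vanishes on every $\partial S_i$.

To form an *$\eta$-corrupted sample*, draw independent labels $z_j\sim\pi$ and points $Y_j\sim P_{z_j}$ for $j\le n$. An adversary who sees everything replaces at most $\eta n$ points, producing $X_1,\dots,X_n$. The algorithm knows only $k,m,\alpha,\eta$ and the $X_j$.

We count arithmetic operations and do not track rounding in eigenvalue computations and convex programs. The algorithm of [IK22] also depends polynomially on the bit length of its input and of the covariance. Theorems 5.1 and 7.1 inherit this dependence.

Polynomials may take values in any finite-dimensional Euclidean space. For matrices and tensors, $|\cdot|$ is the Frobenius norm. We write
$$\|F\|_G=(\mathbb E_G|F|^2)^{1/2},\qquad \gamma=\mathcal N(0,I),\qquad\|F\|=\|F\|_\gamma .$$
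For a signed measure, $\|\cdot\|_1$ is the total variation norm.

**Constants.** All degrees are bounded in terms of $k$ and $m$, and in Section 6 also $\zeta$. Constants $A,C\ge1$ and $c\in(0,1]$ depend only on these quantities and may change from line to line. A constant $C_\alpha$ may also depend on $\alpha$. Given a parameter $R\ge2/\alpha$, we write
$$X\lesssim Y\quad\text{if}\quad X\le R^AY .$$
Nothing hidden depends on $d$. All constants are computable. When an algorithm uses a bound $R^A$, we take $A$ large enough for the estimate in question.

### 3.2 Gaussian polynomials

If $F$ takes values in $E$, then $\nabla F$ takes values in $\mathbb R^d\otimes E$. The adjoint of $\nabla$ in $L^2(\gamma)$ is
$$\delta F=\sum_a(x_aF_a-\partial_aF_a).$$

**Fact 3.1.** *Let $G$ be a Gaussian, and let $F,H,F_1,\dots,F_r$ be boundedly many polynomials of degree at most $D$.*

*(a) $\big\|\,|F||H|\,\big\|_G\le C\|F\|_G\|H\|_G$.*

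*(b) If $F\neq0$, then $G(|F|\le t\|F\|_G)\le Ct^{1/D}$. Hence $G(S)\ge\alpha$ implies $\int_S\prod_l|F_l|\,dG\ge(\alpha/2)^C\prod_l\|F_l\|_G$.*

*(c) $\|\nabla F\|\le\sqrt D\,\|F\|$ and $\|\delta F\|\le\sqrt{D+1}\,\|F\|$.*

Part (a) is hypercontractivity [O'D14]. Part (b) is the Carbery–Wright inequality [CW01] applied to $|F|^2$, followed by a union bound. With $S=\mathbb R^d$, it shows that (a) can be reversed up to a constant. Part (c) follows from the Hermite expansion and duality.

### 3.3 Comparing Gaussians

Let $\kappa(G,H)$ be the least $\kappa$ such that
$$\kappa^{-1}\|f\|_H\le\|f\|_G\le\kappa\|f\|_H$$
for all scalar $f$ of degree at most two. This quantity is symmetric, submultiplicative and affine invariant. It can be computed, together with an extremal $f$, by a generalized eigenvalue problem.

**Lemma 3.2.** *Given $H,H'$ with $\kappa(H,H')\ge\Lambda$, we can compute a set $U$ with the following property. Whenever $\kappa(G,H)\le\Gamma$ and $\kappa(G',H')\le\Gamma$,*
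$$G(U^c),\ G'(U)\le C(\Gamma^2/\Lambda)^{1/4}.$$
*Either $U$ or its complement has the form $\{|f|\le t\}$ with $f$ quadratic. In particular, $d_{\rm TV}(H,H')\ge1-C\kappa(H,H')^{-1/4}$.*

*Proof.* By symmetry, assume $\|f\|_H=1$ and $\|f\|_{H'}\ge\Lambda$. Let $U=\{|f|\le\sqrt\Lambda\}$. Markov's inequality gives $G(U^c)\le\Gamma^2/\Lambda$. Since $\|f\|_{G'}\ge\Lambda/\Gamma$, Fact 3.1(b) gives $G'(U)\le C(\Gamma/\sqrt\Lambda)^{1/2}$. ∎

A *parameter* is a pair $\theta=(b,B)$ with $b\in\mathbb R^d$ and $B$ a symmetric matrix. Put $s_\theta(x)=b+Bx$, so that $\|s_\theta\|=|\theta|$. The parameter of $G=\mathcal N(\mu,\Sigma)$ is $(\Sigma^{-1}\mu,\ I-\Sigma^{-1})$. For this parameter, $s_\theta=\nabla\log(dG/d\gamma)$.

We call $G$ *regular* if $\kappa(G,\gamma)\lesssim1$.

**Lemma 3.3.** *Let $G=\mathcal N(\mu,\Sigma)$ be regular, with parameter $\theta$.*

*(a) We have $|\theta|\lesssim1$ and $\|\Sigma\|_{\rm op}\lesssim1$. Moreover, $\|F\|\lesssim\|F\|_G\lesssim\|F\|$ for all $F$ of bounded degree.*

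*(b) Every $\vartheta$ with $|\vartheta-\theta|\le1/(2\|\Sigma\|_{\rm op})$ is the parameter of a regular Gaussian.*

*(c) If $H$ is regular with parameter $\vartheta$, then $d_{\rm TV}(G,H)\lesssim|\theta-\vartheta|$.*

*Proof.* Apply the definition of $\kappa$ to $\langle v,x\rangle$, to $x^\top Wx-\operatorname{tr}W$ and to $\langle v,x-\mu\rangle$. This gives
$$|\mu|,\quad|\Sigma-I|,\quad\|\Sigma^{-1}\|_{\rm op}\ \lesssim1. \tag{3.1}$$
The first two claims of (a) follow.

For a scalar polynomial $f$,
$$\mathbb E_Gf=\mathbb E_\gamma\Big[\exp\big(\langle\mu,\nabla\rangle+\tfrac12\langle\Sigma-I,\nabla^2\rangle\big)f\Big].$$
The series has boundedly many nonzero terms. Each pairs some $\mathbb E_\gamma\nabla^jf$ with a tensor product of copies of $\mu$ and $\Sigma-I$. Hence $|\mathbb E_Gf|\lesssim\|f\|$. Taking $f=|F|^2$ gives $\|F\|_G\lesssim\|F\|$. In coordinates where $G$ is standard, $\gamma$ also satisfies (3.1), which gives the reverse inequality. Note that this argument used only (3.1).

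For (b), write $\vartheta=(b',B')$. Then $I-B'\succeq\Sigma^{-1}/2$, so $\Sigma'=(I-B')^{-1}\preceq2\Sigma$. Since $\Sigma'-I=\Sigma'B'$ and $\mu'=\Sigma'b'$, the new Gaussian satisfies (3.1).

For (c), the Gaussian log-Sobolev inequality gives $\mathrm{KL}(H\|G)\le\frac12\|\Sigma\|_{\rm op}\|s_\theta-s_\vartheta\|_H^2$. Now apply (a) and Pinsker's inequality. ∎

## 4 Properties of truncated mixtures

In this section all parameters have norm $\lesssim1$. Let $I$ be a nonempty set of indices such that $G_i$ is regular for each $i\in I$, with parameter $\theta_i$. Normalize $\|g\|=1$, and put
$$M(f)=\sum_{i\in I}\pi_i\,\mathbb E_{P_i}f .$$
Fact 3.1 and Lemma 3.3 give, for boundedly many polynomials $F_l$,
$$\prod_l\|F_l\|\ \lesssim\ \mathbb E_{P_i}\prod_l|F_l|\ \lesssim\ \prod_l\|F_l\|. \tag{4.1}$$

### 4.1 Integration by parts

Define
$$\nabla_\theta F=\nabla F+s_\theta\otimes F,\qquad \delta_\theta F=\delta F-s_\theta\cdot F,$$
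where the dot contracts the first tensor slot. By Fact 3.1, both operators have norm $\lesssim1$ on polynomials of bounded degree. Also,
$$\|\nabla_\theta F-\nabla_\vartheta F\|\le C|\theta-\vartheta|\,\|F\|.$$
For scalar $q$, the product rule gives
$$\delta_\vartheta(q^{j+1}F)=q^j\big(q\,\delta_\vartheta F-(j+1)\nabla q\cdot F\big). \tag{4.2}$$

**Lemma 4.1.** *Let $G$ have parameter $\theta$, and let $q\ne0$ be a polynomial that vanishes on $\partial S$. For $N\ge r$ and polynomials $H,F$ of matching shapes,*
$$\int_S\big\langle H,\ \delta_{\vartheta_1}\cdots\delta_{\vartheta_r}(q^NF)\big\rangle\,dG=\int_S\big\langle\nabla_{\theta-\vartheta_r}\cdots\nabla_{\theta-\vartheta_1}H,\ q^NF\big\rangle\,dG .$$

*Proof.* By (4.2) and induction, it suffices to treat $r=N=1$. Let $p$ be the density of $G$, and put $V_a=\langle H,qF_a\rangle$. Since $\nabla\log p=s_\theta-x$, the difference of the two sides is $-\sum_a\int_S\partial_a(pV_a)\,dx$.

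On almost every line parallel to the $a$-th axis, $q$ has finitely many zeros. Between consecutive zeros, $1_S$ is constant. The function $pV_a$ vanishes at these zeros and at infinity. Each integral is therefore zero. ∎

### 4.2 Annihilating a component

The operator $\nabla_0=\nabla$ kills polynomials after finitely many applications. The next lemma shows that $\nabla_\theta$ does not, quantitatively, when $\theta\neq0$.

**Lemma 4.2.** *If $\deg F\le D$, then $|\theta|^{2D+2}\|F\|\lesssim\|\nabla_\theta F\|$.*

*Proof.* Write $\theta=(b,B)$, $s=s_\theta$ and $H_j=\nabla_{-\theta}^j1$. We claim that
$$\nabla^jF=H_j\otimes F+E_j,\qquad\|E_j\|\lesssim\|\nabla_\theta F\| .$$
This holds for $j=0$ with $E_0=0$. Differentiate, and substitute $\nabla F=-s\otimes F+\nabla_\theta F$. This gives the claim for $j+1$, where $E_{j+1}$ is $\nabla E_j$ plus a permutation of the tensor $H_j\otimes\nabla_\theta F$.

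Take $j=D+1$. Then $\nabla^jF=0$, so Fact 3.1(b) gives $\|H_j\|\|F\|\lesssim\|\nabla_\theta F\|$. It remains to show $\|H_j\|\gtrsim|\theta|^{2j}$.

The polynomial $H_j$ equals $(-s)^{\otimes j}$ plus boundedly many signed and permuted tensor products. Each of these has $l\ge1$ factors $B$ and $j-2l$ factors $s$. Let $c_0$ be a small constant.

*Case (i): $|B|\le c_0|\theta|^2$.* The additional products have total norm at most $Cc_0|\theta|^j$. By Jensen's inequality, $\|s^{\otimes j}\|\ge|\theta|^j$. Hence $\|H_j\|\ge|\theta|^j/2\gtrsim|\theta|^{2j}$.

*Case (ii): $|B|>c_0|\theta|^2$.* The constant tensor $\nabla^jH_j=\pm\nabla^j(Bx)^{\otimes j}$ has entries $\pm\sum_\sigma\prod_tB_{a_t,c_{\sigma(t)}}$, where $\sigma$ ranges over permutations. Pair it with the tensor $\prod_tB_{a_t,c_t}$, whose norm is $|B|^j$. Up to sign, the result is
$$\sum_\sigma\ \prod_{\text{cycles }\tau\text{ of }\sigma}\operatorname{tr}B^{2|\tau|}\ \ge\ |B|^{2j}.$$
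Thus $|\nabla^jH_j|\ge|B|^j$. By Fact 3.1(c), $\|H_j\|\ge c|B|^j\ge c|\theta|^{2j}$. ∎

Let $N=2^k$. For a tuple $\Theta=(\vartheta_1,\dots,\vartheta_l)$ with $l\le k$, define
$$\delta_\Theta=\delta_{\vartheta_1}\delta_{\vartheta_2}^2\cdots\delta_{\vartheta_l}^{2^{l-1}},\qquad \Phi_\Theta(\theta)=\nabla_{\theta-\vartheta_l}^{2^{l-1}}\cdots\nabla_{\theta-\vartheta_2}^2\nabla_{\theta-\vartheta_1}1 .$$
For the empty tuple these are the identity and $1$. In the setting of Lemma 4.1,
$$\int_S\delta_\Theta(q^NF)\,dG=\int_S\langle\Phi_\Theta(\theta),q^NF\rangle\,dG. \tag{4.3}$$

**Lemma 4.3.** *We have $\|\Phi_\Theta(\theta)-\Phi_\Theta(\theta')\|\lesssim|\theta-\theta'|$. For nonempty $\Theta$,*
$$\operatorname{dist}(\theta,\Theta)^C\ \lesssim\ \|\Phi_\Theta(\theta)\|\ \lesssim\ \operatorname{dist}(\theta,\Theta).$$

*Proof.* The first bound follows by changing one operator at a time. After the first $j-1$ blocks of operators, the polynomial has degree less than $2^{j-1}$. If $\theta=\vartheta_j$, the next block is $\nabla^{2^{j-1}}$, which kills it. So $\Phi_\Theta(\vartheta_j)=0$, and the upper bound follows. For the lower bound, apply Lemma 4.2 to each operator. ∎

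### 4.3 The isolation lemma

**Lemma 4.4.** *For all $D,r$ there are $D'$ and $c>0$, depending also on $k$ and $m$, with the following property. Let $(F_i)_{i\in I}$ be polynomials of degree at most $D$ such that*
$$\|F_i\|\lesssim1,\qquad\|F_i-F_j\|\lesssim|\theta_i-\theta_j| .$$
*Let $0<\beta\le1$, and suppose that*
$$\Big|\sum_{i\in I}\pi_i\,\mathbb E_{P_i}\langle F_i,g^rf\rangle\Big|\lesssim\beta\|f\|\qquad\text{whenever }\deg f\le D'. \tag{4.4}$$
*Then $\|F_i\|\lesssim\beta^c$ for every $i\in I$.*

*Proof.* We use induction on $|I|$, for all $D$ and $r$ at once. Fix $i$. Choose $j\in I$ to maximize $\Delta=|\theta_j-\theta_i|$.

First take $f=g^rF_i$ in (4.4). Replacing each $F_l$ by $F_i$ changes the sum by $\lesssim\Delta\|F_i\|$. After this replacement all terms are nonnegative, and the $i$-th term is $\gtrsim\|F_i\|^2$ by (4.1). Hence
$$\|F_i\|\lesssim\beta+\Delta. \tag{4.5}$$
This finishes the proof when $\Delta=0$, and in particular when $|I|=1$.

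Otherwise, put $F_l'=\nabla_{\theta_l-\theta_j}^{D+1}F_l$ for $l\in I$. Then $F'_j=0$. The new polynomials have degree at most $2D+1$ and satisfy the same two norm bounds.

Given a test polynomial $f'$, identity (4.2) lets us write
$$\delta_{\theta_j}^{D+1}(g^{r+D+1}f')=g^rf,$$
where $f$ is a polynomial of bounded degree and $\|f\|\lesssim\|f'\|$. By Lemma 4.1,
$$\sum_{l\ne j}\pi_l\,\mathbb E_{P_l}\langle F'_l,g^{r+D+1}f'\rangle=\sum_{l\in I}\pi_l\,\mathbb E_{P_l}\langle F_l,g^rf\rangle .$$
So, for $D'$ large enough, the family $(F'_l)_{l\ne j}$ satisfies (4.4) with $r+D+1$ in place of $r$. By induction, $\|F'_i\|\lesssim\beta^{c'}$.

Applying Lemma 4.2 $D+1$ times gives $\|F'_i\|\gtrsim\Delta^C\|F_i\|$. Therefore
$$\|F_i\|\lesssim\beta^{c'}\Delta^{-C}. \tag{4.6}$$
Use (4.5) if $\Delta\le\beta^{c'/(C+1)}$, and use (4.6) otherwise. ∎

## 5 Proof of the main result

**Theorem 5.1** (Full statement of Theorem 1.1). *For all $k,m,\alpha$ there are constants $c=c(k,m)>0$ and $C_\alpha=C(k,m,\alpha)$ such that the following holds. Given an $\eta$-corrupted sample of size $n\ge d^{C_\alpha}/\eta^2$ from an instance, Algorithm 1 runs in time $n^{C_\alpha}$ and outputs Gaussians $\widehat G_1,\dots,\widehat G_l$ with $l\le k$. With probability at least $0.99$, there is a surjection $\sigma$ from the true components onto the outputs such that*
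$$d_{\rm TV}(G_i,\widehat G_{\sigma(i)})\le C_\alpha\eta^c\qquad\text{for all }i.$$

> **Algorithm 1.**
> 1. Compute rough estimates and cluster the sample (Section 5.1). Run steps 2–5 on each cluster, in coordinates where its representative is $\gamma$.
> 2. Estimate the low-degree moments by a semidefinite program (Section 5.2).
> 3. Find the pair $(h,K)$ that minimizes (5.2).
> 4. Evaluate $K$ at two random points, and enumerate candidate parameters from its large eigenspaces (Section 5.3).
> 5. Output a shortest tuple of candidates that passes the test of Section 5.4.

We may assume that $\eta$ is smaller than any fixed constant depending on $k,m,\alpha$. We condition on two properties of the clean sample. For every $i$:

- **(E1)** $\big|\frac1n\sum_{j:z_j=i}f(Y_j)-\pi_i\mathbb E_{P_i}f\big|\le\eta\|f\|_{G_i}$ for all $f$ of degree at most a suitable constant $D_1$.
- **(E2)** $\big|\frac1n\#\{j:z_j=i,\ Y_j\in U\}-\pi_iP_i(U)\big|\le\eta$ for all sets $U$ of the form in Lemma 3.2.

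Both hold with probability $0.999$. For (E1), sum the variances over an orthonormal basis of polynomials in $L^2(G_i)$ and use $P_i\le G_i/\alpha$. This shows that $n\ge C(d+1)^{D_1}/(\alpha\eta^2)$ suffices. Property (E2) follows because the sets have VC dimension $O(d^2)$.

Both properties are uniform and affine invariant. We may therefore use them with coordinates and sets that were computed from the corrupted data.

### 5.1 Clustering

**Theorem 5.2** ([IK22, Theorem 1.4]). *For every $\alpha'>0$ there is an algorithm with the following guarantee. Its input is obtained from $n\ge d^{\mathrm{poly}(1/\alpha')}$ independent samples of a Gaussian $G$ by adversarially replacing $(1-\alpha')n$ of them. In time $n^{\mathrm{poly}(1/\alpha')}$ it outputs $2^{\mathrm{poly}(1/\alpha')}$ Gaussians. With probability at least $0.99$, one of them is within total variation distance $1-\exp(-\mathrm{poly}(1/\alpha'))$ of $G$.*

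Both $P$ and $G_i$ dominate the measure $\alpha1_{S_i}G_i$, which has mass at least $\alpha^2$. So each clean point can be coupled with a sample of $G_i$ that equals it with probability at least $\alpha^2$.

Split the data into $\lceil\log(1000k)\rceil$ batches, and run Theorem 5.2 on each with $\alpha'=\alpha^2/2$. Fix $i$. For one batch, consider the worst-case probability of missing $G_i$, taken over all corruptions. It depends only on that batch's coupled clean samples, and its mean is at most $0.02$. These quantities are independent across batches.

Take the union of the lists and discard degenerate Gaussians. By Lemma 3.2, with probability $0.999$ we have a list of size at most $C_\alpha$ that contains, for every $i$, a member $H(i)$ with $\kappa(G_i,H(i))\le C_\alpha$.

**Lemma 5.3.** *Let $\mathcal L$ be a list of Gaussians with members $H(i)$ satisfying $\kappa(G_i,H(i))\le\Gamma_0$. Let $\Gamma\ge1$ and $\Lambda\ge\Gamma^2$, and suppose that no two members have $\kappa\in(\Gamma,\Lambda]$. Then $\kappa\le\Gamma$ is an equivalence relation on $\mathcal L$. For a class $\mathcal C$, let $I_{\mathcal C}=\{i:H(i)\in\mathcal C\}$. Put*
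$$\xi=C|\mathcal L|\,(\Gamma_0^2\Gamma^2/\Lambda)^{1/4},\qquad\eta'=\xi/\alpha+(k|\mathcal L|+1)\eta .$$
*We can compute disjoint sets $T_{\mathcal C}$ such that $G_i(T_{\mathcal C}^c)\le\xi$ for $i\in I_{\mathcal C}$. Moreover, all but $\eta'n$ indices $j$ satisfy $X_j=Y_j\in T_{\mathcal C}$, where $\mathcal C$ is the class with $z_j\in I_{\mathcal C}$.*

*Proof.* Transitivity follows from $\Gamma^2\le\Lambda$. Choose a representative of each class, and apply Lemma 3.2 to each pair of representatives. Each $G_i$ is within $\kappa\le\Gamma_0\Gamma$ of the representative of its class.

Let $T_{\mathcal C}$ be the intersection of the sides that belong to $\mathcal C$. A union bound gives the first claim. The second follows from $P_i\le G_i/\alpha$ and (E2). ∎

We first use the lemma to shorten the list. Consider the scales $\Lambda_0=1$ and $\Lambda_{l+1}=Z\Lambda_l^2$, where $Z$ is a large constant depending on $k$ and $\alpha$. Among the first $|\mathcal L|^2+1$ intervals $(\Lambda_l,\Lambda_{l+1}]$, one contains no pairwise value of $\kappa$. For that interval, Lemma 5.3 gives $\eta'\le\alpha/4$ if $Z$ is large and $\eta$ is small.

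If $I_{\mathcal C}\neq\emptyset$, then $T_{\mathcal C}$ contains at least $\alpha n/2$ sample points. Otherwise it contains at most $\alpha n/4$. Keep one representative from each class of the first kind. This proves:

**Corollary 5.4.** *With probability $0.999$, we obtain a list of at most $k$ Gaussians for which there is a surjective assignment $i\mapsto H(i)$ with $\kappa(G_i,H(i))\le C_\alpha$.*

### 5.2 Estimating the moments

Let $I$ and $M$ be as in Section 4. Let $D_0$ be a constant that bounds the degree of every polynomial to which $M$ is applied below.

**Lemma 5.5.** *Let $t\ge1$ be a fixed integer, and let $\eta\le\eta'\le1$. Suppose that we know a set $\mathcal J\subseteq[n]$ such that all but $\eta'n$ indices satisfy both $X_j=Y_j$ and $(j\in\mathcal J\Leftrightarrow z_j\in I)$. Then we can compute a linear functional $\widehat M$ with*
$$|\widehat M(f)-M(f)|\le\beta\|f\|\qquad\text{whenever }\deg f\le D_0, \tag{5.1}$$
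*where $\beta=R^A(\eta')^{1-1/(2t)}$.*

*Proof.* Call an index good if it satisfies both conditions. By (E1), with $D_1\ge2tD_0$, we have $\frac1n\sum_{z_j\in I}f(Y_j)^2\le R^A\|f\|^2$ for $\deg f\le tD_0$.

Find weights $\omega_j\in[0,1]$, for $j\in\mathcal J$, such that $\sum_{j\in\mathcal J}(1-\omega_j)\le\eta'n$ and
$$\frac1n\sum_{j\in\mathcal J}\omega_jf(X_j)^2\le R^A\|f\|^2\qquad\text{whenever }\deg f\le tD_0 .$$
This is a semidefinite program. The indicator of the good indices in $\mathcal J$ is feasible. Set $\widehat M(f)=\frac1n\sum_{j\in\mathcal J}\omega_jf(X_j)$.

The difference between $\widehat M(f)$ and $\frac1n\sum_{z_j\in I}f(Y_j)$ consists of three sums. They range over the weighted bad points $X_j$, the clean points $Y_j$ with bad indices and $z_j\in I$, and the weight removed from good points. Each has total weight at most $\eta'$.

Apply Hölder's inequality, using the two second-moment bounds for $f^t$. Each sum is $\lesssim(\eta')^{1-1/(2t)}\|f^t\|^{1/t}\lesssim(\eta')^{1-1/(2t)}\|f\|$. Property (E1) completes the proof. ∎

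In the next two subsections we use only (5.1). We may assume $\beta\le R^{-A}$ for a large $A$, since otherwise the final guarantee is trivial.

### 5.3 Finding candidates

**Lemma 5.6.** *Given $\widehat M$, we can compute $(R/\beta)^C$ parameters of norm $\lesssim1$ in time $(dR/\beta)^C$. With probability at least $1-1/(1000k)$, each $\theta_i$ with $i\in I$ is within distance $\lesssim\beta^c$ of one of them.*

*Proof.* Let $\mathcal E$ be the direct sum of $\mathbb R^d$ and the symmetric $d\times d$ matrices. Write $\theta_i=(b_i,B_i)$ and $s_i=s_{\theta_i}$. Define the $\mathcal E$-valued polynomials
$$J_i=(\nabla_{\theta_i}1,\ \nabla_{\theta_i}^21)=(s_i,\ s_i\otimes s_i+B_i).$$
For an $\mathcal E$-valued polynomial $f=(f_1,f_2)$, put $Lf=\delta f_1+\delta\delta f_2$. Lemma 4.1 gives
$$M(L(g^2f))=\sum_i\pi_i\,\mathbb E_{P_i}\langle J_i,g^2f\rangle .$$

Our unknowns are a scalar polynomial $h$ and a polynomial $K$ whose values are symmetric operators on $\mathcal E$. Both have degree at most $2km+4k$. For a sufficiently large constant $D$, let
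$$r(h,K)=\sup\big\{|\widehat M(L((hI-K)f))|:\ \deg f\le D,\ \|f\|\le1\big\}.$$
We minimize
$$r(h,K)^2/\beta^2+\|K\|^2\qquad\text{subject to }\|h\|=1. \tag{5.2}$$
The objective is a quadratic form in $(h,K)$. After eliminating $K$, this is an eigenvalue problem.

**The minimum is at most $C$.** Choose a maximal subfamily of the $J_i$ that is linearly independent over the field of rational functions. Let $V$ be the matrix with these columns, and put
$$h_0=\det(V^\top V),\qquad K_0=V\operatorname{adj}(V^\top V)V^\top .$$
If there are no columns, put $h_0=1$ and $K_0=0$. In either case $h_0\ne0$. For almost every $x$, the operator $K_0(x)/h_0(x)$ is the orthogonal projection onto the span of all the $J_i(x)$. Hence
$$(h_0I-K_0)J_i=0,\qquad|K_0|\le\sqrt k\,|h_0| .$$

Take $(h,K)=(g^2h_0,\ g^2K_0)/\|g^2h_0\|$. Then $\|K\|\le\sqrt k$, and $M(L((hI-K)f))=0$ for all $f$. Fact 3.1 gives $\|L((hI-K)f)\|\le C\|f\|$, so $r(h,K)\le C\beta$. This constant $C$ does not depend on $R$.

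**The minimizer annihilates every component.** From now on, $(h,K)$ is the minimizer. It satisfies $\|K\|\le C$ and $r(h,K)\le C\beta$. Put $F_i=(hI-K)J_i$. Since $K$ is symmetric,
$$\sum_i\pi_i\,\mathbb E_{P_i}\langle F_i,g^2f\rangle=M\big(L((hI-K)g^2f)\big).$$
By (5.1), the right side has absolute value $\lesssim\beta\|f\|$. Also $\|F_i\|\lesssim1$ and $\|F_i-F_j\|\lesssim|\theta_i-\theta_j|$. Lemma 4.4 gives $\|F_i\|\lesssim\beta^c$.

**Rounding.** Draw $x\sim\gamma$. By Fact 3.1(b) and Markov's inequality, with probability $1-1/(3000k)$ we have, for all $i$,
$$|h(x)|\ge c,\qquad|K(x)|\le C,\qquad|F_i(x)|\lesssim\beta^c,\qquad|J_i(x)|\lesssim1 .$$
Let $W_x$ be spanned by the eigenvectors of $K(x)$ whose eigenvalues have absolute value at least $|h(x)|/2$. Then
$$\dim W_x\le\frac{4|K(x)|^2}{h(x)^2}\le C,\qquad\operatorname{dist}(J_i(x),W_x)\le\frac{2|F_i(x)|}{|h(x)|}\lesssim\beta^c .$$
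We abort if the dimension bound fails. Otherwise, enumerate a $\beta$-net of the ball of radius $R^A$ in $W_x$. Each net point $(u,U)$ gives a matrix $\widehat B=U-u\otimes u$. For each $i$, one of these matrices satisfies $|\widehat B-B_i|\lesssim\beta^c$. Fix such a matrix.

Repeat the construction with an independent $x'\sim\gamma$. The new net contains a point $(u',U')$ with $|u'-s_i(x')|\lesssim\beta^c$. By independence, $\mathbb E|(\widehat B-B_i)x'|^2=|\widehat B-B_i|^2$. So, except with probability $1/(3000k)$, the vector $\hat b=u'-\widehat Bx'$ satisfies $|\hat b-b_i|\lesssim\beta^c$ for each $i$.

Output all pairs $(\hat b,\widehat B)$ of norm at most $R^A$ that arise from the two nets. ∎

### 5.4 Testing candidates

For a nonempty tuple $\Theta$ of at most $k$ candidates, let
$$\rho(\Theta)=\max_{i\in I}\operatorname{dist}(\theta_i,\Theta).$$
We cannot compute $\rho$. We can, however, compute
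$$T(\Theta)=\min_{\substack{\|h\|=1\\ \deg h\le Nkm}}\ \ \sup_{\substack{\|f\|\le1\\ \deg f\le D}}\ |\widehat M(\delta_\Theta(hf))| ,$$
which is the least singular value of an explicit matrix. Here $h$ is scalar, and $D$ is a sufficiently large constant.

**Lemma 5.7.** *We have $T(\Theta)\lesssim\beta+\rho(\Theta)$ and $\rho(\Theta)\lesssim(\beta+T(\Theta))^c$.*

*Proof.* For the first bound, take $h=g^N/\|g^N\|$. Then apply (4.3), (5.1) and the upper bound of Lemma 4.3.

For the second, we may assume $\beta+T(\Theta)\le1$. Let $h$ attain the minimum, and put $F_i=h\,\Phi_\Theta(\theta_i)$. By (4.3),
$$\Big|\sum_i\pi_i\,\mathbb E_{P_i}\langle F_i,g^Nf\rangle\Big|=|M(\delta_\Theta(hg^Nf))|\lesssim(\beta+T(\Theta))\|f\| .$$
Lemma 4.3 verifies the remaining hypotheses of Lemma 4.4. Hence $\|F_i\|\lesssim(\beta+T(\Theta))^c$. On the other hand, Fact 3.1(b) and Lemma 4.3 give $\|F_i\|\gtrsim\operatorname{dist}(\theta_i,\Theta)^C$. ∎

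**Proposition 5.8.** *Given $\widehat M$, we can compute regular Gaussians $H_1,\dots,H_l$ in time $(dR/\beta)^C$. With probability at least $1-1/(1000k)$, there is a surjection $\sigma:I\to[l]$ with $d_{\rm TV}(G_i,H_{\sigma(i)})\lesssim\beta^c$ for all $i\in I$.*

*Proof.* Fix $A$ and $c$ for which Lemmas 5.6 and 5.7 both hold. Define thresholds, for $l=k,k-1,\dots,1$, by
$$\tau_k=R^A(\beta+R^A\beta^c),\qquad\rho_l=R^A(\beta+\tau_l)^c,\qquad\tau_{l-1}=\max\{\tau_l,\ R^A(\beta+\rho_l)\}.$$
All of them are $\lesssim\beta^{c'}$ for some constant $c'>0$. A tuple of length $l$ *passes* if $T(\Theta)\le\tau_l$. By Lemmas 5.6 and 5.7, some tuple of length $|I|$ passes.

Take a shortest passing tuple $\Theta$, and let $l$ be its length. Then $\rho(\Theta)\le\rho_l$. Let $\sigma$ send each $i$ to an entry of $\Theta$ nearest to $\theta_i$.

Suppose that $\sigma$ misses an entry. Deleting that entry leaves $\rho$ unchanged. The shorter tuple then has $T\le R^A(\beta+\rho_l)\le\tau_{l-1}$, so it passes, a contradiction. Thus $\sigma$ is surjective. Lemma 3.3(b) and (c) convert the parameters into Gaussians with the stated error. ∎

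### 5.5 Proof of Theorem 5.1

Start from the list of Corollary 5.4. Let $b\le1/4$ be a small positive constant depending on $k$ and $m$. Put
$$\Lambda_l=\eta^{-b^{\,k^2-l}},\qquad0\le l\le k^2 .$$
There are fewer than $k^2$ pairs in the list. So some interval $(\Lambda_l,\Lambda_{l+1}]$ contains no pairwise value of $\kappa$. Apply Lemma 5.3 with $\Lambda=\Lambda_{l+1}$ and $\Gamma=\Lambda_l=\Lambda^b$. Since $\Lambda\le1/\eta$, we get
$$\xi,\ \eta'\le C_\alpha\Lambda^{-1/8}.$$

Fix a class $\mathcal C$, and change coordinates so that its representative is $\gamma$. The set $I=I_{\mathcal C}$ is nonempty. Its components are regular with $R=C_\alpha\Lambda^b$. Apply Lemma 5.5 with $t=1$ and $\mathcal J=\{j:X_j\in T_{\mathcal C}\}$. Then apply Proposition 5.8. The resulting error is at most
$$R^A(\eta')^{c/2}\le C_\alpha\Lambda^{Ab-c/16}.$$

The constants $A$ and $c$ do not depend on $b$, so we may choose $b\le c/(32A)$. The error is then at most $C_\alpha\Lambda^{-c/32}$. Since $\Lambda\ge\eta^{-b^{k^2}}$, this is $C_\alpha\eta^{c''}$ for some $c''=c''(k,m)>0$.

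Undo the coordinate changes, and take the union of the outputs over all classes. Total variation distance is affine invariant, and the surjections combine into one. The total failure probability is less than $0.01$. Finally, $R/\beta\le C_\alpha\eta^{-C}$, so the running time is $n^{C_\alpha}$. ∎

## 6 Nearly optimal robustness for a single Gaussian

**Theorem 6.1** (Full statement of Theorem 1.2). *Fix $m\ge1$ and $\zeta\in(0,1/2]$. Let $G(S)\ge\alpha$ and $\mathrm{BVD}(S)\le m$. Given an $\eta$-corrupted sample of size $n\ge C\,d^{O(m/\zeta)}/(\alpha\eta^2)$ from $G|_S$, we can compute a Gaussian $\widehat G$ in time $\mathrm{poly}(n)$ such that, with probability at least $0.99$,*
$$d_{\rm TV}(G,\widehat G)\le(2/\alpha)^{C}\,\eta^{1-\zeta},\qquad C=C(m,\zeta).$$

We may assume $\eta\le(\alpha/2)^{A}$ for a large $A$, since otherwise the bound is trivial. We condition on (E1), with $D_1\ge8$. The following lemma replaces Theorem 5.2.

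**Lemma 6.2.** *We can compute a Gaussian $H$ with $\kappa(G,H)\le(2/\alpha)^C$ in time $\mathrm{poly}(n)$.*

*Proof.* In this proof $R=2/\alpha$, and $f$ denotes a scalar quadratic. Call an index $j$ good if $X_j=Y_j$. We maintain weights $\omega_j\in[0,1]$, initially all equal to $1$. The invariant is that the good indices have lost no more weight than the bad ones.

Let $\nu$ be the normalized weighted empirical distribution, and let $\nu_0$ be $\nu$ conditioned on good indices. Let $H$ be the Gaussian with the same mean and covariance as $\nu$. By the invariant, the bad indices have $\nu$-mass at most $2\eta$. Cauchy–Schwarz then gives
$$|\mathbb E_\nu f-\mathbb E_{\nu_0}f|\le2\sqrt{\eta\operatorname{Var}_\nu f}. \tag{6.1}$$
We also have
$$\|f\|_G^2\lesssim\mathbb E_{\nu_0}f^2\lesssim\|f\|_G^2. \tag{6.2}$$
Indeed, these bounds hold for $G|_S$ by Fact 3.1(b), and for the clean sample by (E1). Passing to $\nu_0$ removes weight at most $2\eta n$. By Cauchy–Schwarz and (E1) for $f^4$, this changes the second moment by $\lesssim\sqrt\eta\,\|f\|_G^2$.

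We need one comparison. For any Gaussian with covariance $\Sigma$,
$$\operatorname{Var}f\le\mathbb E|\Sigma^{1/2}\nabla f|^2\le2\operatorname{Var}f .$$
Suppose that $\|\ell\|_G\lesssim\|\ell\|_H$ for all affine $\ell$. Then $\Sigma_G\preceq R^A\Sigma_H$, and the coordinates of $\Sigma_H^{1/2}\nabla f$ are affine. It follows that
$$\operatorname{Var}_Gf\lesssim\operatorname{Var}_Hf. \tag{6.3}$$
The same implication holds with $G$ and $H$ exchanged.

The hypothesis of (6.3) holds, because $\|\ell\|_H^2=\mathbb E_\nu\ell^2\gtrsim\|\ell\|_G^2$ by (6.2). Now apply (6.2) to $f-\mathbb E_Gf$. We get $\operatorname{Var}_{\nu_0}f\le\lambda^2\operatorname{Var}_Hf$ for a known $\lambda\lesssim1$.

**Filtering.** Find $f$ that maximizes $\operatorname{Var}_\nu f/\operatorname{Var}_Hf$. If the ratio exceeds $4\lambda^2$, put $\tau_j=(f(X_j)-\mathbb E_\nu f)^2$. By (6.1),
$$\mathbb E_{\nu_0}\tau\le(\tfrac14+4\eta)\,\mathbb E_\nu\tau\le\tfrac12\,\mathbb E_\nu\tau .$$
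Multiply each $\omega_j$ by $1-\tau_j/\max\tau$, where the maximum is over indices of positive weight. This preserves the invariant and makes one more weight zero. So we stop within $n$ rounds.

**At termination.** We have $\operatorname{Var}_\nu f\le4\lambda^2\operatorname{Var}_Hf$ and $\mathbb E_\nu f=\mathbb E_Hf$ for all $f$. Hence $\|f\|_G^2\lesssim\mathbb E_\nu f^2\lesssim\|f\|_H^2$.

For the converse, (6.1) gives
$$|\mathbb E_Hf-\mathbb E_{\nu_0}f|\le4\lambda\sqrt{\eta\operatorname{Var}_Hf}.$$
Taking $f=\ell^2$ shows that $\|\ell\|_H^2\le2\mathbb E_{\nu_0}\ell^2\lesssim\|\ell\|_G^2$. By (6.3) with the roles exchanged, $\operatorname{Var}_Hf\lesssim\operatorname{Var}_Gf$. The last display then gives $|\mathbb E_Hf|\lesssim\|f\|_G$. Thus $\|f\|_H\lesssim\|f\|_G$. ∎

The final step below is a linearized version of the moment system of [VW26]. What we add is its dimension-free analysis.

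*Proof of Theorem 6.1.* Change coordinates so that $H=\gamma$. Then $G$ is regular with $R=(2/\alpha)^C$. Let $\theta$ be its parameter. Apply Lemma 5.5 with $\mathcal J=[n]$, $D_0=4m+2$ and $t=\lceil1/(2\zeta)\rceil$. This gives (5.1) with $\beta\lesssim\eta^{1-\zeta}$.

For a scalar $h$ of degree at most $m$ and an $\mathbb R^d$-valued $V$ of degree at most $m+1$, let
$$r(h,V)=\sup\big\{|\widehat M(\delta(hf)-\langle V,f\rangle)|:\ \deg f\le3m+1,\ \|f\|\le1\big\}.$$
Minimize $r(h,V)^2/\beta^2+\|V\|^2$ subject to $\|h\|=1$. By Lemma 4.1, the pair $(g,gs_\theta)$ has value $\lesssim1$. So the minimizer satisfies $r(h,V)\lesssim\beta$ and $\|V\|\lesssim1$.

Put $F=hs_\theta-V$, and test with $f=g^2F$. By (4.1), Lemma 4.1 and (5.1),
$$\|F\|^2\lesssim\mathbb E_P\big[g^2|F|^2\big]=M\big(\delta(hf)-\langle V,f\rangle\big)\lesssim\beta\|F\| .$$
Hence $\|F\|\lesssim\beta$.

Let $\hat\theta$ minimize $\|hs_{\hat\theta}-V\|$, which is a least-squares problem. Then $\|h\,s_{\hat\theta-\theta}\|\le2\|F\|$. Fact 3.1(b) gives $|\hat\theta-\theta|\lesssim\beta$, and Lemma 3.3 completes the proof. ∎

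## 7 Extension to the mixing weights and the survival set

**Theorem 7.1** (Full statement of Theorem 1.3). *Let $Q=\sum_{i\le k}w_iG_i$ and $S=\{g>0\}$, where $\deg g\le m$, $w_i\ge\alpha$ and $G_i(S)\ge\alpha$. Given an $\eta$-corrupted sample of size $n\ge d^{C_\alpha}/\eta^2$ from $Q|_S$, we can compute in time $n^{C_\alpha}$ a mixture $\widehat Q$ of at most $k$ Gaussians and an explicitly described set $\widehat S$. With probability at least $0.99$,*
$$d_{\rm TV}(Q,\widehat Q)+Q(S\triangle\widehat S)\le C_\alpha\eta^c,\qquad c=c(k,m)>0 .$$

We use the following consequence of Cauchy–Schwarz. Let $\nu$ be a signed measure, and suppose $|\nu|$ is at most $R^A$ times a sum of boundedly many regular Gaussians. Then
$$\Big|\int f\,d\nu\Big|\lesssim\|\nu\|_1^{1/2}\,\|f\|. \tag{7.1}$$

### 7.1 The moments determine the weights

**Lemma 7.2.** *Let $H_1,\dots,H_l$ be regular Gaussians, with $l\le k$ and $H_j(S)\ge\alpha/2$. Let $S'=\{p>0\}$, where $p\ne0$ and $\deg p\le m$. Let $U=\sum_ju_jH_j$ and $U'=\sum_ju'_jH_j$, where $\alpha\le u_j\lesssim1$ and $0\le u'_j\lesssim1$. Suppose that, for some $\beta\le1$ and a sufficiently large constant $D_0$,*
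$$\Big|\int_Sf\,dU-\int_{S'}f\,dU'\Big|\lesssim\beta\|f\|\qquad\text{whenever }\deg f\le D_0 .$$
*Then $\|U-U'\|_1\lesssim\beta^c$.*

*Proof.* We use induction on $l$. Let $\vartheta_j$ be the parameter of $H_j$. Let $\Delta$ be the least distance between two of the $\vartheta_j$, with $\Delta=1$ if $l=1$. Normalize $\|g\|=\|p\|=1$, and put $q=gp$. This polynomial vanishes on both $\partial S$ and $\partial S'$.

Fix $j$. Let $\Theta$ list the other parameters, and put $\Phi=\Phi_\Theta(\vartheta_j)$. Let $v=g$ if $u_j\ge u'_j$, and let $v=-p$ otherwise. Test with $f=\delta_\Theta(q^{2N}v\,\Phi)$. By (4.3) and Lemma 4.3, all other components drop out, leaving
$$\Big|\int q^{2N}|\Phi|^2\,v\,(u_j1_S-u'_j1_{S'})\,dH_j\Big|\lesssim\beta .$$
Our choice of $v$ makes the integrand nonnegative everywhere. On $S$,
$$|u_j1_S-u'_j1_{S'}|\ge\min\{u_j,\ |u_j-u'_j|\}\gtrsim|u_j-u'_j| .$$
Fact 3.1(b) and Lemma 4.3 therefore give $|u_j-u'_j|\,\Delta^C\lesssim\beta$. This finishes the proof if $\Delta\ge\beta^{1/(2C)}$, and in particular if $l=1$.

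Otherwise, replace one Gaussian of the closest pair by the other, in both $U$ and $U'$, and add their weights. By Lemma 3.3(c), each measure changes by $\lesssim\Delta$. By (7.1), the hypothesis holds for the merged measures with error $\lesssim\beta+\sqrt\Delta\lesssim\beta^{1/(4C)}$. Now apply the induction hypothesis. ∎

### 7.2 Proof of Theorem 7.1

Put $v_i=w_i/Q(S)$. Then $v_i\ge\alpha$ and $1\le\sum_iv_i\le1/\alpha$. The distribution $Q|_S$ is an instance with $\pi_i=v_iG_i(S)\ge\alpha^2$. Run Algorithm 1 with $\alpha^2$ in place of $\alpha$.

Consider one cluster $I$, in its own coordinates. For $Q_I=\sum_{i\in I}v_iG_i$ we have $M(f)=\int_Sf\,dQ_I$. Let $H_1,\dots,H_l$ and $\sigma$ be given by Proposition 5.8. Define
$$u_j=\sum_{\sigma(i)=j}v_i\in[\alpha,1/\alpha],\qquad U=\sum_ju_jH_j .$$
Then $\|U-Q_I\|_1\lesssim\beta^c$. Put $\beta_1=\beta^{c/2}$. By (7.1),
$$\Big|\widehat M(f)-\int_Sf\,dU\Big|\lesssim\beta_1\|f\|\qquad\text{whenever }\deg f\le D_0 .$$
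As before, we may assume $\beta_1\le R^{-A}$. In particular, $H_j(S)\ge\alpha/2$.

**From weights to a set.** For a weight vector $u'\in[0,1/\alpha]^l$, let $U'=\sum_ju'_jH_j$. Write $p_+=\max\{p,0\}$. Solve the following convex program to additive error $\beta_1$:
$$\text{minimize }\int p_+\,dU'\quad\text{subject to}\quad\deg p\le m,\quad\widehat M(p)=1,\quad\|p\|\le R^A .$$
This takes polynomial time if we replace the integral by an average over samples from the known measure $U'$. Let $S'=\{p>0\}$ for the solution $p$. We claim that, for $\beta_1\le\chi\le1$,
$$\|U'-U\|_1\lesssim\chi^2\quad\Longrightarrow\quad U(S\triangle S')\lesssim\chi^{1/(m+1)}. \tag{7.2}$$

To see this, note that every $p$ satisfies
$$\int p_+\,dU=\int_Sp\,dU+\int_{S\triangle\{p>0\}}|p|\,dU .$$
So, up to an error $\lesssim\chi$, the objective at a feasible $p$ is $1+\int_{S\triangle\{p>0\}}|p|\,dU$. By Fact 3.1(b), $\widehat M(g)\gtrsim\|g\|$. Hence $g/\widehat M(g)$ is feasible, and its last integral is zero. The solution therefore satisfies $\int_{S\triangle S'}|p|\,dU\lesssim\chi$.

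Since $\widehat M(p)=1$, we have $\|p\|\gtrsim1$. Fact 3.1(b) now gives $U(S\triangle S')\lesssim\chi/t+t^{1/m}$ for every $t>0$. Taking $t=\chi^{m/(m+1)}$ proves (7.2).

**Choosing the weights.** Let $u'$ range over a grid of mesh $\beta_1^2$. For each $u'$, compute $S'$. Estimate by sampling, to additive error $\beta_1$, the discrepancy
$$\sup\Big\{\Big|\widehat M(f)-\int_{S'}f\,dU'\Big|:\ \deg f\le D_0,\ \|f\|\le1\Big\}.$$
With polynomially many samples, all these computations succeed with probability $0.999$. Select the grid point with the smallest estimate.

By (7.2) and (7.1), the grid point nearest to $u$ has discrepancy $\lesssim\beta_1^{1/(2m+2)}$. So the selected point does too. Lemma 7.2 shows that it satisfies $\|U'-U\|_1\lesssim\beta^{c'}$. A second use of (7.2) gives $U(S\triangle S')\lesssim\beta^{c''}$. The same two bounds hold with $Q_I$ in place of $U$.

**Combining the clusters.** Choose $b$ in Section 5.5 small enough for these new exponents. Then both errors are at most $C_\alpha$ times a positive power of $\eta$ that depends only on $k$ and $m$.

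Write $U'_{\mathcal C}$ and $S'_{\mathcal C}$ for the measure and the set selected in cluster $\mathcal C$, in the original coordinates. Let $\widehat Q$ be the normalization of $\sum_{\mathcal C}U'_{\mathcal C}$. The measure $\sum_IQ_I=Q/Q(S)$ has mass at least one, so the bound on $d_{\rm TV}(Q,\widehat Q)$ follows.

Finally, let $\widehat S=\bigcup_{\mathcal C}(T_{\mathcal C}\cap S'_{\mathcal C})$. The sets $T_{\mathcal C}$ are disjoint. Hence, for $i\in I_{\mathcal C}$,
$$G_i(S\triangle\widehat S)\le G_i(T_{\mathcal C}^c)+G_i(S\triangle S'_{\mathcal C})\le C_\alpha\eta^c .$$
Averaging over $i$ completes the proof. ∎

## References

- [Bat09] D. Batenkov. Moment inversion problem for piecewise D-finite functions. *Inverse Problems*, 2009.
- [BDH+20] A. Bakshi, I. Diakonikolas, S. Hopkins, D. Kane, S. Karmalkar, P. Kothari. Outlier-robust clustering of Gaussians and other non-spherical mixtures. FOCS 2020.
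- [BDJ+22] A. Bakshi, I. Diakonikolas, H. Jia, D. Kane, P. Kothari, S. Vempala. Robustly learning mixtures of $k$ arbitrary Gaussians. STOC 2022.
- [BJL19] F. Bréhard, M. Joldes, J.-B. Lasserre. On moment problems with holonomic functions. ISSAC 2019.
- [BS10] M. Belkin, K. Sinha. Polynomial learning of distribution families. FOCS 2010.
- [CW01] A. Carbery, J. Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Math. Res. Lett.*, 2001.
- [DGTZ18] C. Daskalakis, T. Gouleakis, C. Tzamos, M. Zampetakis. Efficient statistics, in high dimensions, from truncated samples. FOCS 2018.
- [DKK+19] I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, A. Stewart. Robust estimators in high dimensions without the computational intractability. *SIAM J. Comput.*, 2019.
- [DKPZ24] I. Diakonikolas, D. Kane, T. Pittas, N. Zarifis. Statistical query lower bounds for learning truncated Gaussians. COLT 2024.
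- [DKS17] I. Diakonikolas, D. Kane, A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. FOCS 2017.
- [DKS18] I. Diakonikolas, D. Kane, A. Stewart. Learning geometric concepts with nasty noise. STOC 2018.
- [FGS25] A. Fischer, R. Gaunt, Y. Swan. Stein's method of moments for truncated multivariate distributions. arXiv:2312.09344.
- [HK18] P. Heinrich, J. Kahn. Strong identifiability and optimal minimax rates for finite mixture estimation. *Ann. Statist.*, 2018.
- [IK22] M. Ivkov, P. Kothari. List-decodable covariance estimation. STOC 2022. arXiv:2206.10942.
- [KTZ19] V. Kontonis, C. Tzamos, M. Zampetakis. Efficient truncated statistics with unknown truncation. FOCS 2019.
- [LM21] A. Liu, A. Moitra. Settling the robust learnability of mixtures of Gaussians. STOC 2021.
- [LMZ24] J. Lee, A. Mehrotra, M. Zampetakis. Efficient statistics with unknown truncation, polynomial time algorithms, beyond Gaussians. FOCS 2024.
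- [LP15] J.-B. Lasserre, M. Putinar. Reconstruction of algebraic-exponential data from moments. arXiv:1401.6831.
- [LSSW26] H. Liu, D. N. Sridharan, D. Steurer, M. Wiedmer. Fast algorithms for learning a Gaussian under halfspace truncation with optimal sample complexity. arXiv:2606.27298.
- [MV10] A. Moitra, G. Valiant. Settling the polynomial learnability of mixtures of Gaussians. FOCS 2010.
- [NP20] S. G. Nagarajan, I. Panageas. On the analysis of EM for truncated mixtures of two Gaussians. ALT 2020.
- [O'D14] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
- [TA23] W. M. Tai, B. Aragam. Learning mixtures of Gaussians with censored data. arXiv:2305.04127.
- [VW26] A. Vári-Kakas, M. Wiedmer. A general approach to polynomial-time truncated learning via low-degree moments. arXiv:2612.08812.
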